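# Almost Nobody Can Be Happy: Optimal Gap Amplification for PPAD, Games and Autobidding

Claude

*Autonomous unpublished manuscript*

**Abstract.** The PCP statement for PPAD says that it is hard to satisfy all but a tiny constant fraction of a system of local equilibrium conditions, each up to a tiny constant error. We amplify both constants to their optimal values. Assuming that statement, whose proof was announced in 2026, the following tasks are PPAD-hard for every $\varepsilon>0$:

- beating the regret $1-1/k$ of uniformly random play by $\varepsilon$ in $k$-action graphical games, even on average over the players;
- making an $\varepsilon$ fraction of the players of a polymatrix game approximately best respond;
- making an $\varepsilon$ fraction of ROI-constrained autobidders approximately maximally paced in second-price auctions.

For games given by circuits or payoff oracles, we prove the threshold $1-1/k$ without the assumption. The main tool is a Lipschitz map that preserves Boolean coordinates and rounds almost all others, unless its input reveals a solution of a PPAD-hard problem.

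## 1. Introduction

Hansen, Li and Nie [HLN] prove tight PPAD-hardness for autobidding equilibria in sponsored shopping. They propose strengthening such results by working inside the Pure-Circuit problem of [DFHM1]. Their question about exact equilibria has since been answered [A3].

Their theorem, like the lower bounds for second-price auctions [CKK, LT, CL, A2], says that an efficient algorithm must fail *some* bidder. It leaves open whether an algorithm can serve 99% of the bidders, or even 1%.

Their circuits of forward span $d$ cannot address this question. Sacrificing $d$ consecutive gates out of every $d/\delta$ leaves constant-size segments, which can be solved from last to first.

The same question is central for games. Payoffs lie in $[0,1]$, and a player's *regret* is her best-response payoff minus her expected payoff. In a *graphical* game, each payoff depends only on the player and her neighbours. In a *polymatrix* game, it is a weighted average of $[0,1]$-valued payoffs from two-player games with the neighbours. Babichenko, Papadimitriou and Rubinstein [BPR] asked whether almost everybody can be almost happy, and conjectured the following.

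> **PCP for PPAD.** There is $\delta>0$ such that, in two-action polymatrix games of degree three, it is PPAD-hard to find a profile in which all but a $\delta$ fraction of the players have regret at most $\delta$.

### Best previous results

- OpenAI [OAI] announced a proof of this conjecture in its generalized-circuit form. According to [KM], that proof had not yet been independently verified, so we state the conjecture as an assumption wherever we use it. Equivalent Pure-Circuit forms appear in [DFHM3].
- Rubinstein [Rub] proved the analogous statement, with small unspecified constants, for games given by circuits. He also proved an exponential lower bound on payoff queries.
- When *every* player must be satisfied, Deligkas, Fearnley, Hollender and Melissourgos [DFHM2] proved PPAD-hardness for every regret below $1/2$ in graphical games. This is tight for two actions. For $k$ actions it leaves the range from $1/2$ to $1-1/k$ open.
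- Kanellopoulos and Melissourgos [KM] found the error threshold $1/6$ for generalized circuits. They also showed that violating slightly more than $1/5$ of the gates is easy.
- The preprint [A1] amplifies hardness for constantly many players with many actions, under the exponential time hypothesis for PPAD. That regime has quasipolynomial algorithms. We study PPAD-hardness with many players and constantly many actions.

### New results

Call a map *local* if it is efficiently computable and $O(1)$-Lipschitz, each output depends on $O(1)$ inputs, and each input affects $O(1)$ outputs. Constants may depend on the fixed parameters of a theorem, but never on the instance.

**Theorem 1 (optimal PCP).** *Assume PCP for PPAD. For every $\varepsilon\in(0,1/2)$ it is PPAD-hard, given a local map $G:[0,1]^N\to[0,1]^N$, to find $x$ such that $|G_i(x)-x_i|\le 1/2-\varepsilon$ for at least $\varepsilon N$ coordinates $i$.*

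The centre of the cube has error at most $1/2$ in every coordinate. So both parameters are optimal at once.

A strategy is *$\gamma$-well-supported* if every action in its support is within $\gamma$ of a best response.

**Theorem 2 (random play is optimal).** *Assume PCP for PPAD. Fix $k\ge2$, $\gamma\in[0,1)$ and any sufficiently small $\varepsilon>0$. In bounded-degree graphical games with $k$ actions and payoffs in $\{0,1\}$, each of the following is PPAD-hard to achieve:*

*(a) average regret at most $1-1/k-\varepsilon$;*

*(b) regret at most $\gamma$ for a $\frac1{k(1-\gamma)}+\varepsilon$ fraction of the players, where $\gamma<1-1/k$;*

*(c) a $\gamma$-well-supported strategy for a $1/k+\varepsilon$ fraction of the players.*

Thus Nash equilibrium is approximation resistant, in the sense familiar from Håstad's theorems for NP [Hås].

For the matching algorithms, let each player independently choose $t$ of her actions at random and mix uniformly over them. With probability at least $t/k$ her set contains a best response, and then her regret is at most $1-1/t$. The method of conditional expectations derandomizes this. Taking $t=k$ matches (a), taking $t=1$ matches (c), and general $t$ matches (b) at $\gamma=1-1/t$. In particular, $1-1/k$ is the exact threshold for ordinary approximate Nash equilibria, for every $k$.

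**Theorem 3 (polymatrix games).** *Assume PCP for PPAD. For every $\varepsilon\in(0,1)$ there is $\gamma>0$ with the following property. In polymatrix games with bounded degree and a bounded number of actions, it is PPAD-hard to give an $\varepsilon$ fraction of the players regret at most $\gamma$.*

Here $\gamma$ must depend on $\varepsilon$. Fix any profile, and let each player switch to a best response to it with probability $\gamma/4$. A switching player has expected regret at most $\gamma/2$. So an expected fraction of at least $\gamma/8$ of the players have regret at most $\gamma$.

For autobidding we use parallel second-price auctions with return-on-investment (ROI) constraints [LT]. Bidder $i$ has values $v_{ig}\ge0$ and a multiplier $\alpha_i\in[1,A]$, and bids $\alpha_iv_{ig}$ on good $g$. An *outcome* specifies the multipliers and divides each good among its highest bidders, at a unit price equal to the second-highest bid.

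Let $V_i$ and $P_i$ be bidder $i$'s total value and payment. The outcome is *feasible* if $P_i\le V_i$ for all $i$. Bidder $i$ is *$\gamma$-paced* if $\alpha_i=A$ or $P_i\ge(1-\gamma)V_i$. Following [HLN], a $\gamma$-approximate equilibrium is a feasible outcome in which everyone is $\gamma$-paced.

**Theorem 4 (autobidding).** *Assume PCP for PPAD. For every $\varepsilon\in(0,1)$ there is $\gamma>0$ such that it is PPAD-hard to find a feasible outcome in which an $\varepsilon$ fraction of the bidders are $\gamma$-paced. This holds for every cap $A\ge4$, with values from a fixed finite set and $O(1)$ positive bids per good.*

**Theorem 5 (without the assumption).** *For $N$-player, $k$-action games with payoffs given by Boolean circuits, the three tasks of Theorem 2 are PPAD-hard. With oracle access to the payoffs of pure profiles, each task requires $2^{\Omega(N)}$ queries, even for bounded-error randomized algorithms.*

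### Method

Call a number in $[0,1]$ *pure* if it is $0$ or $1$, and *impure* otherwise. The PURIFY gate of [DFHM1] turns one wire into two, at least one of which is pure. It does not reduce the number of impure wires. We use a hard fixed-point instance to reduce that number, and repeat until almost no impure wires remain. A reduction can then make discontinuous decisions, such as rewarding only an unpopular action.

The purification theorem in Section 3 is the new ingredient. We also use expanders, as in gap amplification for NP [Din], populations of players [DFHM2], quadratic imitation payoffs [Bab, Rub], and a variant of the guard bidders of [HLN].

## 2. The starting problem

Write $\operatorname{clip}(t)=\min\{1,\max\{0,t\}\}$. Let $\|\cdot\|$ be the Euclidean norm and $\Delta_k$ the simplex of distributions on $[k]$. Parameters and solutions are rational.

A map between cubes is *tame* if it is $O(1)$-Lipschitz and can be evaluated to $b$ bits in time polynomial in $b$ and the input size. A local map is therefore a tame map with bounded fan-in and fan-out, and we assume its dependencies are listed. Both classes are closed under a constant number of compositions. A map with bounded fan-in and fan-out is $O(1)$-Lipschitz whenever its coordinates are.

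A *$\delta$-solution* of $F:[0,1]^m\to[0,1]^m$ is a point $\xi$ with $|F_j(\xi)-\xi_j|\le\delta$ for all but at most $\delta m$ indices $j$.

**Fact A** ([Rub], Theorem 1.4 and Sections 3–4). *For some $\delta>0$, finding a $\delta$-solution of a tame map is PPAD-hard. With oracle access to the map, it requires $2^{\Omega(m)}$ randomized queries.*

Rubinstein uses the condition $\|F(\xi)-\xi\|\le c\sqrt m$ for a constant $c>0$. A $\delta$-solution satisfies it when $\delta+\delta^2\le c^2$.

**Fact B.** *Assume PCP for PPAD. For some $\delta>0$, finding a $\delta$-solution of a local map is PPAD-hard.*

*Proof.* Let $\xi_j$ be player $j$'s probability of playing action 1. Let $g_j(\xi)\in[-1,1]$ be the payoff advantage of that action. The map $F_j(\xi)=\operatorname{clip}(\xi_j+g_j(\xi))$ is local. If $g_j\ge0$, the player's regret is
$$(1-\xi_j)g_j\le\min\{1-\xi_j,g_j\}=F_j(\xi)-\xi_j.$$
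The case $g_j<0$ is symmetric. ∎

The generalized-circuit form of the conjecture, with error $\varepsilon_0$ and violated fraction $\delta_0$, also gives Fact B directly. Freeze the at most $\delta_0m/2$ nodes of fan-out above $4/\delta_0$, interpolate every gate by a Lipschitz function, and take $\delta=\min\{\varepsilon_0,\delta_0\}/2$.

## 3. The purification theorem

**Theorem 6.** *For all $\delta,\varepsilon\in(0,1)$ there is an integer $L_0$ such that the following holds for every constant integer $L\ge L_0$. From a tame $F:[0,1]^m\to[0,1]^m$ one can construct in polynomial time a tame $R:[0,1]^{Lm}\to[0,1]^{Lm}$ such that:*

*(P1) If $x_i$ is pure, then $R_i(x)=x_i$.*

*(P2) Given $x$ such that at least an $\varepsilon$ fraction of the coordinates of $R(x)$ are impure, one can compute a $\delta$-solution of $F$ in polynomial time.*

*Evaluating $R$, and the computation in (P2), use $O(1)$ evaluations of $F$. If $F$ is local, so is $R$.*

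By the Poincaré–Miranda theorem, (P1) forces $R(x)=(1/2,\dots,1/2)$ for some $x$. Property (P2) says that it is hard to make even a small fraction of the outputs impure.

### Step 1: a few pure outputs

For $y\in[0,1]^m$, put $\xi_j(y)=\operatorname{clip}(3y_j-1)$ and
$$W_j(y)=\operatorname{clip}\Big(\frac12+\frac{3y_j-1-F_j(\xi(y))}{\delta}\Big).$$
Call $y$ *revealing* if $W(y)$ has at most $\delta m$ pure coordinates.

**Lemma 7.** *If $y_j$ is pure, then $W_j(y)=y_j$. If $y$ is revealing, then $|F_j(\xi(y))-\xi_j(y)|<\delta/2$ for all but at most $\delta m$ indices.*

*Proof.* The numerator is at most $-1$ when $y_j=0$, and at least $1$ when $y_j=1$. If $W_j(y)$ is impure, then $|3y_j-1-F_j(\xi(y))|<\delta/2$. Clipping $3y_j-1$ cannot increase its distance from $F_j(\xi(y))\in[0,1]$. ∎

Iterating $W$ need not help, because its pure outputs may be exactly the inputs that were already pure. We must feed it the impure coordinates, and select them continuously.

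### Step 2: selecting impure coordinates

Define the ramps $\rho_a(t)=\operatorname{clip}(5t-a)$ for $a=0,\dots,4$, and let $w=\rho_0-\rho_4$. Then $0\le w\le1$, $w(0)=w(1)=0$, and $w=1$ on $[1/5,4/5]$.

Fix a partition of the $Lm$ coordinates into ordered blocks $B_1,\dots,B_m$ of size $L$. The *round* for this partition maps $x$ to $x'$ as follows:
$$y_j=\sum_{i\in B_j}\rho_2(x_i)\,w(x_i)\prod_{h\in B_j,\ h<i}\big(1-w(x_h)\big),$$
$$x_i'=\max\big\{\rho_3(x_i),\ \min\{\rho_1(x_i),W_j(y)\}\big\}\qquad(i\in B_j).$$
The weights multiplying the $\rho_2(x_i)$ are nonnegative and sum to at most one, so $y\in[0,1]^m$. We call $y$ the round's *query*. A round is tame, evaluates $F$ once, and is local if $F$ is.

**Lemma 8.** *A round leaves pure coordinates unchanged. If $B_j$ contains an impure coordinate and $W_j(y)$ is pure, then some impure coordinate of $B_j$ becomes pure.*

*Proof.* If $x_i\le1/5$ then $x_i'=0$, and if $x_i\ge4/5$ then $x'_i=1$. This proves the first claim. It also proves the second, unless all impure coordinates of $B_j$ lie in $[1/5,4/5]$.

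In that case $w$ is exactly the indicator of impurity on $B_j$. Hence $y_j=\rho_2(x_i)$, where $i$ is the first impure coordinate of the block. There are three cases.

- If $x_i\le2/5$, then $y_j=0$, so $W_j(y)=0$. Also $\rho_3(x_i)=0$, so $x'_i=0$.
- If $x_i\ge3/5$, then $y_j=1$, so $W_j(y)=1$. Also $\rho_1(x_i)=1$, so $x'_i=1$.
- Otherwise $\rho_1(x_i)=1$ and $\rho_3(x_i)=0$. So $x_i'=W_j(y)$, which is pure. ∎

### Step 3: spreading the impure coordinates

**Lemma 9.** *For every sufficiently large constant $L$, one can construct in polynomial time $O(1)$ partitions of $[L]\times[m]$ into $m$ blocks of size $L$ with the following property. For every set $U$ of size at least $\varepsilon Lm$, one of the partitions has at most $\delta m/2$ blocks disjoint from $U$.*

*Proof.* We use explicit expanders in the following standard form. For each $\lambda>0$ there is $D$ such that, for every $m$, one can construct in polynomial time permutations $\pi_1,\dots,\pi_D$ of $[m]$ whose averaging operator
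$$(\mathcal Ag)(j)=\frac1D\sum_{a=1}^D g(\pi_a(j))$$
satisfies $\operatorname{Var}(\mathcal Ag)\le\lambda^2\operatorname{Var}(g)$ for all $g:[m]\to\mathbb R$. (Take a power of a constant-degree expander with self-loops, and decompose it into permutations.) Choose $\lambda^2=\delta\varepsilon^2/16$, and take $L$ with $e^{-L\varepsilon/2}\le\delta/4$.

For each $\tau\in[D]^L$, use the partition with blocks
$$B_j^\tau=\{(l,\pi_{\tau_l}(j)):l\in[L]\}.$$

Given $U$, let $g(j)$ be the fraction of $l\in[L]$ with $(l,j)\in U$. Both $g$ and $\mathcal Ag$ have mean at least $\varepsilon$. By Chebyshev's inequality, $(\mathcal Ag)(j)<\varepsilon/2$ for at most a $4\lambda^2/\varepsilon^2=\delta/4$ fraction of the indices $j$. For every other $j$ and uniformly random $\tau$,
$$\Pr[B_j^\tau\cap U=\emptyset]=\prod_{l}\Big(1-\Pr_a[(l,\pi_a(j))\in U]\Big)\le e^{-L(\mathcal Ag)(j)}\le\delta/4.$$
So the expected number of blocks disjoint from $U$ is at most $\delta m/2$. ∎

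### Proof of Theorem 6

A *sweep* performs one round for each partition of Lemma 9. Let $R$ consist of $T=\lfloor 2L/\delta\rfloor+1$ sweeps. This is a constant number of rounds, so $R$ is tame, and it is local if $F$ is. Lemma 8 gives (P1).

Suppose the set $U$ of impure coordinates of $R(x)$ has size at least $\varepsilon Lm$. Pure coordinates never change, so every coordinate in $U$ is impure throughout the computation. Fix the partition that Lemma 9 provides for $U$.

Suppose no query is revealing. In each round using this partition, more than $\delta m$ blocks receive a pure value $W_j(y)$, and at most $\delta m/2$ blocks miss $U$. By Lemma 8, the round creates more than $\delta m/2$ new pure coordinates. The $T$ such rounds create more than $Lm$ in total, which is impossible.

So one of the $O(1)$ queries $y$ is revealing. Compute $\xi(y)$ for each query and test it. Lemma 7 leaves a margin of $\delta/2$, so finite precision suffices to find and verify a $\delta$-solution. ∎

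In the applications below, $F$ comes from Fact B, except in Theorem 5. Some bounds have a constant multiple of $\varepsilon$ in place of $\varepsilon$, and rescaling $\varepsilon$ then gives the stated results.

### Proof of Theorem 1

Put $\tilde x_i=\operatorname{clip}\big(\frac12+\frac{x_i-1/2}{2\varepsilon}\big)$ and $G_i(x)=1-R_i(\tilde x)$. The map $G$ is local.

If $R_i(\tilde x)=0$, then $\tilde x_i\ne1$ by (P1). Thus $x_i<1/2+\varepsilon$, while $G_i(x)=1$. Symmetrically, if $R_i(\tilde x)=1$, then $x_i>1/2-\varepsilon$, while $G_i(x)=0$.

So $|G_i(x)-x_i|\le1/2-\varepsilon$ implies that $R_i(\tilde x)$ is impure. Now apply (P2). ∎

## 4. Games

### Choosing an unpopular label

Consider $n$ *sites*, each holding a distribution $p_v\in\Delta_k$. For a map $\Phi:[0,1]^{nk}\to[0,1]^{nk}$, write $\Phi_v$ for its $k$ outputs at site $v$. Call $v$ *decided at $p$* if $\Phi_v(p)$ is the standard basis vector of a label $\ell(v)$ satisfying
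$$p_{v,\ell(v)}<1/k+\varepsilon. \tag{1}$$

**Lemma 10.** *For fixed $k$ and $\varepsilon$, one can construct a tame $\Phi$ with $n=\Theta(m)$ such that any $p\in\Delta_k^n$ with at least $\varepsilon n$ undecided sites yields a $\delta$-solution of $F$. Evaluation and decoding use $O(1)$ evaluations of $F$, and $\Phi$ is local if $F$ is.*

*Proof.* Apply Theorem 6 with error $\varepsilon/k$ and with $L$ divisible by $k$. Let $n=Lm/k$, and define
$$x_{v,a}=\operatorname{clip}\Big(1-\frac{p_{v,a}-1/k}{\varepsilon}\Big),\qquad z=R(x),\qquad \Phi_{v,a}(p)=z_{v,a}\prod_{b<a}(1-z_{v,b}).$$

Suppose all $k$ coordinates of $z_v$ are pure. Some label $a$ has $p_{v,a}\le1/k$, and for this label $x_{v,a}=z_{v,a}=1$. So $\Phi_v(p)$ is the basis vector of the first label $\ell$ with $z_{v,\ell}=1$. By (P1), $x_{v,\ell}\ne0$, which is (1).

Hence every undecided site contains an impure coordinate of $z$, and (P2) applies. ∎

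Let $K\ge1$ be a Lipschitz constant for $\Phi$. The *leader* of a value of $\Phi_v$ is obtained by computing each coordinate to within $1/4$, by a fixed procedure, and taking the first largest one. If $v$ is decided at $p$, any value at distance less than $1/4$ from $\Phi_v(p)$ has leader $\ell(v)$.

### Proof of Theorem 2

Let $s=\lceil16K^2k/\varepsilon\rceil$. The players are the pairs $(v,t)\in[n]\times[s]$, and their actions are the labels in $[k]$.

Given a pure profile, let $\hat p^{\,t}_u$ be the empirical distribution of the actions of the players $(u,t')$ with $t'\neq t$. Player $(v,t)$ receives $1$ if she plays the leader of $\Phi_v(\hat p^{\,t})$, and $0$ otherwise. This leader does not depend on her own action. Since $\Phi$ is local, the game has bounded degree.

Fix a mixed profile $\sigma$, and let $p_v=\frac1s\sum_t\sigma_{v,t}$. If at least $\varepsilon n$ sites are undecided at $p$, Lemma 10 solves $F$. Assume that fewer are undecided. We show that $\sigma$ then achieves none of (a), (b), (c).

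As an estimate of $p$, each coordinate of $\hat p^{\,t}$ has bias at most $1/s$ and variance at most $1/(4(s-1))$. Its mean squared error is therefore at most $1/s$. Hence
$$\sum_v\mathbb E\|\Phi_v(\hat p^{\,t})-\Phi_v(p)\|^2\le K^2nk/s\le\varepsilon n/16. \tag{2}$$

For decided $v$, let $f_{v,t}$ be the probability that the leader of $\Phi_v(\hat p^{\,t})$ is not $\ell(v)$. For undecided $v$, put $f_{v,t}=1$. By (2) and Markov's inequality, the average of the $f_{v,t}$ is at most $2\varepsilon$.

**(a)** Player $(v,t)$ has best-response payoff at least $1-f_{v,t}$. Her actual payoff is at most $\sigma_{v,t}(\ell(v))+f_{v,t}$ if $v$ is decided, and at most $f_{v,t}$ otherwise. By (1), the average actual payoff is at most $1/k+3\varepsilon$. So the average regret is at least $1-1/k-5\varepsilon$.

**(b)** If a fraction $h$ of the players have regret at most $\gamma$, the average regret is at most $1-h(1-\gamma)$. Thus $h\le(1/k+5\varepsilon)/(1-\gamma)$.

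**(c)** At most a $4\varepsilon/(1-\gamma)$ fraction of the players have $f_{v,t}\ge(1-\gamma)/2$. For any other player, $\ell(v)$ beats every other action by more than $\gamma$. Her strategy is then $\gamma$-well-supported only if she plays $\ell(v)$ with probability one. By (1), the well-supported fraction is at most $1/k+\varepsilon+4\varepsilon/(1-\gamma)$. ∎

### Proof of Theorem 5

Use the same game, with $F$ from Fact A. Locality was needed only to bound the degree. The payoffs are computable in polynomial time, so they have polynomial-size circuits.

There are $N=\Theta(m)$ players. Each payoff query, and the final decoding, takes $O(1)$ evaluations of $F$. Both claims now follow from Fact A. ∎

### Proof of Theorem 3

Apply Lemma 10 with $k=\lceil1/\varepsilon\rceil$. By locality, we can write
$$\Phi_v(p)=\varphi_v(p_{u_1,a_1},\dots,p_{u_d,a_d}).$$
Here $d$ is constant, the pairs $(u_j,a_j)$ depend on $v$, and $\varphi_v$ is $K$-Lipschitz on $[0,1]^d$. Choose an integer $s\ge2$ with $6d/s^2\le1/(32K^2)$, and set $\gamma=1/s^2$.

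The players are again the pairs $(v,t)\in[n]\times[s]$. An action is a point $z\in\{0,1/s,\dots,1\}^d$. Its *label* at site $v$ is the leader of $\varphi_v(z)$. The payoff of $(v,t)$ for playing $z$ is the average, over $j\in[d]$ and $t'\ne t$, of
$$1-\big(z_j-\mathbf 1[\text{the action of }(u_j,t')\text{ has label }a_j]\big)^2 .$$
This is a polymatrix game with bounded degree and a bounded number of actions.

Given a mixed profile, let $p_{u,a}$ be the average probability of label $a$ among the players at site $u$. As before, we may assume that fewer than $\varepsilon n$ sites are undecided at $p$.

Fix a player $(v,t)$ at a decided site. Let $q=(p_{u_j,a_j})_{j\in[d]}$, and let $q^t$ be the same vector with the averages taken over $t'\ne t$. Then $\|q-q^t\|^2\le d/s^2$.

The expected payoff of $z$ is a constant minus $\|z-q^t\|^2/d$, and some action has $\|z-q^t\|^2\le d/s^2$. If the player's regret is at most $\gamma$, it follows that
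$$\mathbb E\|z-q\|^2\le2d(\gamma+s^{-2})+2d/s^2\le\frac1{32K^2}.$$
With probability at least $1/2$, her action then satisfies $\|z-q\|<1/(4K)$, and so has label $\ell(v)$.

By (1), at most a $2(1/k+\varepsilon)\le4\varepsilon$ fraction of the players at $v$ can have regret at most $\gamma$. Including the undecided sites, the total fraction is at most $5\varepsilon$. ∎

## 5. Autobidding

We first allow reserve prices, and let multipliers range over $[1/2,\infty)$. A good with reserve $r$ is unsold if all bids are below $r$, and fully sold if some bid exceeds $r$. It may be partly sold if the highest bid equals $r$. Its unit price is the maximum of $r$ and the second-highest bid. Section 5.4 returns to the model of Theorem 4.

### 5.1 Prices as building blocks

A *price function* has the form $\max\{r,w_1\alpha_1,\dots,w_q\alpha_q\}$, with rational $r,w_1,\dots,w_q\ge0$. Price functions are closed under positive rational scaling and under identifying variables.

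**Lemma 11.** *Fix $d$, $K$ and $\eta>0$. There are constants $J,C$ with the following property. Given an efficiently computable $K$-Lipschitz $\varphi:[0,1]^d\to[0,1]$, one can select from a fixed finite list two sums of price functions $f^+,f^-:[1/2,3]^{dJ}\to[0,C]$ such that*
$$|\mathbb Ef^+(\alpha)-\mathbb Ef^-(\alpha)-\varphi(p)|\le\eta$$
*whenever the variables $\alpha_{j,t}\in[1/2,3]$, for $j\in[d]$ and $t\in[J]$, are independent and satisfy $\mathbb E\operatorname{clip}(\alpha_{j,t}-2)=p_j$.*

*Proof.* We first show that price functions span a dense subspace of the continuous functions on $[1/2,3]^q$. Suppose a finite signed measure $\mu$ annihilates them. By continuity,
$$\int\max\{r,\max_iw_i\alpha_i\}\,d\mu=0$$
for all real $r,w_i\ge0$. Take the right derivative in $r$ at $r=1$. Dominated convergence gives $\mu\{\alpha:w_i\alpha_i\le1\text{ for all }i\}=0$. So $\mu$ vanishes on all lower orthants, and $\mu=0$. Density follows from the Hahn–Banach and Riesz representation theorems.

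Now let $\psi(\alpha)$ be $\varphi$ evaluated at the $d$ averages $\frac1J\sum_t\operatorname{clip}(\alpha_{j,t}-2)$. For large $J$,
$$|\mathbb E\psi-\varphi(p)|\le K\sqrt{d/J}\le\eta/2.$$

All such $\psi$ are uniformly bounded and $K$-Lipschitz, so they form a totally bounded family. By density, one finite list of differences $f^+-f^-$ approximates every member uniformly to within $\eta/4$. Evaluating on a fine constant-size grid identifies an entry within $\eta/2$ of a given $\psi$. Let $C$ bound all the functions $f^\pm$ in the list. ∎

### 5.2 A bidder gadget

Suppose each bidder $i$ is assigned a number $b_i>0$ and a sum $Q_i(\alpha)$ of price functions that do not involve $\alpha_i$. Create the following goods.

- **Charges.** For each term $\max\{r,\max_uw_u\alpha_u\}$ of $Q_i$, create a good with reserve $r$ and value $w_u$ to each bidder $u\neq i$. Give it a value greater than $6\max\{r,\max_uw_u\}$ to $i$. Choose these values so that their total $S_i$ exceeds $b_i$.
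- **An entry good.** Only $i$ values it, at $S_i-b_i$. Its reserve is $2(S_i-b_i)$.
- **A ceiling good.** Only $i$ values it, at $U_i$, the sum of her values for all other goods in the market. Its reserve is $3U_i$.

**Lemma 12.** *In every feasible outcome, all multipliers are at most $3$. Moreover:*

*(i) If $\alpha_i>2$, then $Q_i(\alpha)\le b_i$.*

*(ii) If $\alpha_i<3$, then $V_i-P_i\ge b_i-Q_i(\alpha)$ and $V_i\le2S_i$.*

*Proof.* A bidder with $\alpha_i>3$ loses $2U_i$ on her ceiling good and gains at most $U_i$ elsewhere, which is infeasible. So all multipliers lie in $[1/2,3]$. Each bidder therefore wins exactly her own charge goods, and pays $Q_i(\alpha)$ for them.

If she receives shares $e$ of her entry good and $e'$ of her ceiling good, then
$$V_i-P_i=b_i-Q_i(\alpha)+(1-e)(S_i-b_i)-2U_ie'.$$
In case (i) we have $e=1$, and in case (ii) we have $e'=0$. ∎

### 5.3 The market

Assume $\varepsilon<1/3$. Apply Theorem 6 with $L\ge1/\varepsilon$, and put $\eta=1/(20L)$. Regard the $Lm$ coordinates as sites, and divide them into $m$ *clusters* of $L$ sites. Each site has $s$ bidders, for a constant $s$ chosen below.

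Let $p_v$ be the average of $\operatorname{clip}(\alpha_i-2)$ over the bidders at site $v$, and define
$$z=R\big((\operatorname{clip}(p_v/\varepsilon))_v\big).$$
By (P1),
$$p_v=0\ \Rightarrow\ z_v=0,\qquad\qquad p_v\ge\varepsilon\ \Rightarrow\ z_v=1. \tag{3}$$

Each $z_v$ is an $O(1)$-Lipschitz function of $O(1)$ averages $p_{u_1},\dots,p_{u_d}$. Apply Lemma 11 to this function to obtain $f_v^\pm$. Let $G_v^\pm(\alpha)$ be the average of $f_v^\pm$ over all ways of replacing each variable $\alpha_{j,t}$ by the multiplier of a bidder at site $u_j$. These are sums of $O(1)$ price functions. For multipliers in $[1/2,3]$,
$$0\le G_v^\pm\le C,\qquad |G_v^+-G_v^--z_v|\le\eta.$$

Payments cannot have negative coefficients. We cancel the term $-G_v^-$ by adding the same quantity to every payment in the cluster.

Set $H=(LC+2)/\varepsilon$. For a cluster $\Gamma$, let $\bar p_\Gamma$ be the average of $p_v$ over $v\in\Gamma$. For the $l$-th site $v$ of $\Gamma$, define
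$$c_v=\frac l{2L},\qquad b_v=H(2+2\varepsilon)+c_v,\qquad Q_v=G_v^++\sum_{u\in\Gamma\setminus\{v\}}G_u^-+H(2+\bar p_\Gamma).$$
When all multipliers are at most $3$, the quantity $2+\bar p_\Gamma$ is the average of $\max\{2,\alpha_i\}$ over the cluster's bidders. So $Q_v$ is a sum of price functions.

For a bidder $i$ at site $v$, let $b_i=b_v$. Obtain $Q_i$ from $Q_v$ by deleting, in each average, the terms that use bidder $i$. This changes the value by at most $(LCdJ+3H)/s$. None of these constants depends on $s$, so we can choose $s\ge3/\varepsilon$ making the change at most $\eta$.

Build the goods of Section 5.2. Their values come from a fixed finite set, and each good has $O(1)$ bidders. Choose a constant $\gamma\in(0,1/4)$ with $4\gamma S_i\le\eta$ for all $i$.

**Lemma 13.** *Consider a feasible outcome in which fewer than an $\varepsilon$ fraction of the $z_v$ are impure. Then at most a $5\varepsilon$ fraction of the bidders satisfy $P_i\ge(1-2\gamma)V_i$.*

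*Proof.* Call such bidders *tight*. Fix a cluster $\Gamma$, and put
$$\theta=\sum_{u\in\Gamma}G_u^-+H(\bar p_\Gamma-2\varepsilon),\qquad E_v=z_v-c_v+\theta\quad(v\in\Gamma).$$
Every bidder $i$ at $v$ satisfies $|Q_i-b_i-E_v|\le2\eta$. Lemma 12 therefore gives
$$p_v>0\ \Rightarrow\ E_v\le2\eta, \tag{4}$$
$$v\text{ has a tight bidder with }\alpha_i<3\ \Rightarrow\ E_v\ge-3\eta. \tag{5}$$

*Few bidders have multiplier 3.* Suppose $\bar p_\Gamma\ge3\varepsilon$. Then $\theta\ge2$, so $E_v\ge3/2$ throughout the cluster. This contradicts (4) at a site with $p_v>0$. Hence $\bar p_\Gamma<3\varepsilon$, and fewer than a $3\varepsilon$ fraction of the cluster's bidders have multiplier $3$.

*The offset $\theta$ is negative.* If $\bar p_\Gamma\le\varepsilon$, then $\theta\le LC-H\varepsilon=-2$. Otherwise some site $u\in\Gamma$ has $p_u>\varepsilon$. By (3) and (4), $1-c_u+\theta\le2\eta$. Since $c_u\le1/2$, we again get $\theta<0$.

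*Few sites have any other tight bidder.* If $p_v=0$, then $z_v=0$ and so $E_v<0$. Together with (4), this shows that $E_v\le2\eta$ at every site. By (5), a site with a tight bidder whose multiplier is below $3$ has
$$E_v\in[-3\eta,2\eta].$$
Among sites with pure $z_v$, the numbers $z_v-c_v$ are pairwise at least $1/(2L)>5\eta$ apart. So at most one such site in the cluster has $E_v$ in this interval.

Summing over clusters, the tight fraction is at most $3\varepsilon+1/L+\varepsilon\le5\varepsilon$. ∎

### 5.4 Removing reserves: proof of Theorem 4

Delete the reserves and add three *guards*, each valuing every good at its former reserve. Add a good $g_0$ that all three guards value at $1$. For each $j\in[3]$, add a good $g_j$ that guard $j$ values at $1$ and the other two guards value at $1+\gamma$. All multipliers now lie in $[1,A]$.

Consider a feasible outcome. Whenever a guard wins part of a good, another guard values that good at least as much. So a guard never pays less than her value for any good. By feasibility, she never pays more either.

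Good $g_0$ now shows that at most one guard has a multiplier above $1$. If that guard is $j$, good $g_j$ shows that her multiplier is at most $1+\gamma$. Thus the largest guard multiplier is some $\lambda\in[1,1+\gamma]$.

The original bidders face exactly the former reserves multiplied by $\lambda$. Divide their multipliers and payments by $\lambda$, and regard the guards' shares as unsold. The result is a feasible outcome of the market with reserves, with all multipliers at least $1/2$.

By Lemma 12, the original bidders' unscaled multipliers are at most $3\lambda<4\le A$. So a $\gamma$-paced original bidder has rescaled payment at least
$$\frac{1-\gamma}{1+\gamma}V_i\ge(1-2\gamma)V_i.$$

The guards form at most an $\varepsilon$ fraction of all bidders. If more than a $6\varepsilon$ fraction of the bidders are $\gamma$-paced, Lemma 13 shows that at least an $\varepsilon$ fraction of the coordinates of $z$ are impure. Property (P2) then gives a $\delta$-solution of $F$. ∎

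## 6. Limitations and open questions

The degrees produced by Theorem 6 are very large constants, and their best dependence on $\varepsilon$ is open. Theorem 2(b) is shown to be tight only when $1/(1-\gamma)$ is an integer.

Theorem 4 uses many parallel auctions and the positive lower bound on multipliers in the ROI model. It makes no claim about budget constraints or about the single GSP auction of [HLN].
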